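\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[text={6.75in,9.5in},centering,letterpaper]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{hypothesis}{Hypothesis}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\p}{\partial}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\hJ}{\hat{J}}
\newcommand{\hp}{\hat{\varphi}}

\title{\vspace{-40pt}Mixing in Ginzburg-Landau Systems: \\ Arbitrarily Large Data}
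\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the real Ginzburg-Landau equation on $\R$, and a class of rotation-invariant gradient Reaction-Diffusion systems containing it. The initial data differ by an arbitrary $H^1$ function from wave trains with wavenumbers $k_\pm$ and phases $\phi_\pm$ at $\pm\infty$. We prove that diffusive mixing is global in a band $|k_\pm|\le\epsilon$ which is determined by the equation alone. Every solution resolves into the self-similar mixing profile and finitely many holes. For an open and dense set of data there are no holes, phase slips cease in finite time, and the solution converges uniformly, phase included, to a self-similar modulated wave train. The data may have any number of zeros and arbitrarily long unstable stretches. The main new tool is a local winding density which remains meaningful through phase slips, and which obeys a conservation law up to a source quadratic in time derivatives. It turns the energy, which is unbounded below relative to a wave train, into a coercive functional.
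\end{abstract}

\section{Introduction}

This paper concerns the two-component Reaction-Diffusion systems
\begin{equation}\label{eqn}
u_t=u_{xx}+\lambda(|u|^2)u,\qquad \lambda=-2U',\qquad x\in\R,\quad t\ge0,\quad u\in\C .
\end{equation}
The choice $U(s)=\frac14(1-s)^2$ gives the real Ginzburg-Landau equation $u_t=u_{xx}+u-|u|^2u$. The wave trains of (\ref{eqn}) are the equilibria $re^{i(kx+\phi)}$ with $\lambda(r^2)=k^2$. We prescribe one wave train at each end of the line, and ask what the solution does in between. To this end, fix a smooth function $u^\flat$ equal to $r_\pm e^{i(k_\pm x+\phi_\pm)}$ for $\pm x\ge1$, write $\phi_d=\phi_+-\phi_-$, and take
\begin{equation}\label{data}
u(0,\cdot)=u_0\in\cX:=u^\flat+H^1(\R,\C).
\end{equation}
The space $\cX$ carries the $H^1$ metric.

The expected answer is diffusive mixing: the local wavenumber should approach a function of $x/\sqrt t$. For the Ginzburg-Landau equation this problem goes back to Collet and Eckmann \cite{CE}. Mixing was proved by Bricmont and Kupiainen \cite{BK} for small $k_\pm$, and by Gallay and Mielke \cite{GM} for all Eckhaus-stable $k_\pm$, in both cases for small perturbations of a well-prepared profile. For general Reaction-Diffusion systems with $k_+=k_-$, small phase offsets were treated in \cite{SSSU,JNRZ}. Iyer and Sandstede \cite{IS} opened the large data problem by allowing large offsets, and Alexopoulos and de Rijk \cite{AdR} extended this to large, nonlocalized phase modulations. In all of these works the solution is uniformly close to a slowly modulated wave train at every time. In particular it always has a phase, and no wavelength is created or destroyed.

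Here we remove this restriction for (\ref{eqn}). We assume that $|k_\pm|\le\epsilon$, but \textit{$\epsilon$ is fixed before the data are chosen, and the data are then arbitrary.} Such solutions pass through zero, and their winding number jumps when they do. These events are called phase slips; see \cite{EGW}. They are energetically favorable: replacing $n$ wavelengths by a constant lowers the energy by about $\pi|k|n$. A wave train with $k\neq0$ is therefore an infinite reservoir of energy, however small $k$ may be, and one must show that a large disturbance cannot keep drawing on it.

The large data results we know of do not address this point. Energy flux bounds give local convergence to the set of all equilibria along most times \cite{GS}, but do not identify the limit. The global results of Risler \cite{R} concern solutions that tend to nondegenerate homogeneous equilibria at infinity. Mielke and Schindler \cite{MS} prove global convergence to mixing profiles for mass-action systems, where the end states are homogeneous and a convex entropy is available.

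\subsection{Main Results}

\begin{hypothesis}\label{hyp}
$U\in C^\infty([0,\infty))$ satisfies $U>0$ on $[0,1)$, $U(1)=0$, $U''(1)>0$, and $U'>0$ on $(1,\infty)$.
\end{hypothesis}

We need several explicit profiles. The \textit{current} of $u$ is $J=\operatorname{Im}(\bar uu_x)$. For small $j$ there is a unique wave train with current $j$ and amplitude near $1$. Its amplitude $r(j)$ and wavenumber $q(j)$ are the smooth functions determined by
\[
\lambda(r^2)=q^2,\qquad r^2q=j,\qquad r(0)=1 .
\]
Thus $q(0)=0$ and $q'(0)=1$. We always take $k_\pm=q(j_\pm)$ and $r_\pm=r(j_\pm)$. The phase diffusion equation is
\begin{equation}\label{pde}
k_t=(D(k)k_x)_x,\qquad D(q(j)):=\frac1{r(j)^2q'(j)} .
\end{equation}
For the Ginzburg-Landau equation, $D(k)=(1-3k^2)/(1-k^2)$. Let $k_\ast(z)$, $z=x/\sqrt t$, be the monotone self-similar solution of (\ref{pde}) with $k_\ast(\pm\infty)=k_\pm$; see \cite{GM,MS2}. Set
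\begin{equation}\label{profiles}
j_\ast=q^{-1}(k_\ast),\qquad r_\ast=r(j_\ast),\qquad \Phi_\ast=zk_\ast+2D(k_\ast)k_\ast',\qquad
e_\ast(z)=\int_{-\infty}^z\frac{c_\ast}{D(k_\ast(y))}\exp\Big(-\int_0^y\frac{s\ud s}{2D(k_\ast(s))}\Big)\ud y,
\end{equation}
where $c_\ast$ is such that $e_\ast(\infty)=1$. Then $\Phi_\ast'=k_\ast=k_-+(k_+-k_-)e_\ast$. When $k_+=k_-$, $e_\ast$ is a Gaussian error function.

Finally, for small $j$ there is an equilibrium $S_j$ with current $j$ whose modulus has a single dip, at $x=0$, and tends to $r(j)$ at $\pm\infty$. This is the saddle of Langer and Ambegaokar \cite{LA}, and we call it a \textit{hole}. For the Ginzburg-Landau equation, $S_0=\tanh(x/\sqrt2)$.

\begin{theorem}[All data]\label{thm.1}
Assume Hypothesis \ref{hyp}. There are $\epsilon,\kappa,c>0$, depending only on $U$, with the following property. Let $|k_\pm|\le\epsilon$, let $\phi_\pm\in\R$, and let $u_0\in\cX$ be arbitrary. Then there is an integer $N=N(u_0)\ge0$ such that, for all sufficiently large $t$,
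\begin{equation}\label{main.a}
\|u_t(t)\|_{L^2}+\|J(t)-j_\ast(\cdot/\sqrt t)\|_{L^\infty}\le t^{-\kappa},
\end{equation}
and there are $N$ disjoint intervals $I_l=\{|x-x_l(t)|\le c\log t\}$ and phases $\vartheta_l(t)$ for which
\begin{align}\label{main.b}
\big|u-e^{i\vartheta_l}S_{j_\ast(x_l/\sqrt t)}(x-x_l)\big|&\le t^{-\kappa}\quad\text{on } I_l,\\ \label{main.c}
\big||u|-r_\ast(x/\sqrt t)\big|+\big|u_x-ik_\ast(x/\sqrt t)u\big|&\le t^{-\kappa}\quad\text{on }\R\setminus\textstyle\bigcup_l I_l .
\end{align}
\end{theorem}

\begin{theorem}[Generic data]\label{thm.2}
In the same setting, $\cX_0=\{u_0:N(u_0)=0\}$ is open and dense in $\cX$. If $u_0\in\cX_0$, then $u(t,\cdot)$ has no zeros for large $t$, and there is an $n\in\mathbb Z$ such that, with $z=x/\sqrt t$,
\begin{equation}\label{main.d}
\lim_{t\to\infty}\,\sup_{x\in\R}\Big|u(t,x)-r_\ast(z)\exp\Big(i\big[\sqrt t\,\Phi_\ast(z)+\phi_-+(\phi_d+2\pi n)e_\ast(z)\big]\Big)\Big|=0 .
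\end{equation}
\end{theorem}

Thus a generic perturbation, of whatever size, leaves behind only the integer $n$.

\begin{remark}
Holes cannot be omitted from Theorem \ref{thm.1}. The equilibrium $S_j$ is itself admissible, with $k_+=k_-$. Also, every odd initial datum has $N\ge1$, because $u(t,0)=0$ for all $t$.
\end{remark}

\begin{remark}[Scope]
The theorems do not contain those of \cite{IS,AdR}, which apply to general systems, or that of \cite{GM}, which covers the whole Eckhaus band. We use the gradient structure and the rotation symmetry, and our $\epsilon$ is not explicit.
\end{remark}

\begin{remark}[Notation]
We write $\langle a,b\rangle=\operatorname{Re}(\bar ab)$ and $\|\cdot\|_p=\|\cdot\|_{L^p(\R)}$. Unless stated otherwise, the constants $c,C>0$ and those implicit in $\lesssim$, $\simeq$, $O(\cdot)$ depend only on $U$. The letter $M$ denotes a bound for $\|u_0-u^\flat\|_{H^1}$, and $C(M)$ may also depend on $u^\flat$. Where $u\ne0$ we write $u=\rho e^{i\theta}$.
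\end{remark}

\subsection{Outline of Proof}

Let $e=\frac12|u_x|^2+U(|u|^2)$, so that
\begin{equation}\label{energy}
e_t=\p_x\langle u_x,u_t\rangle-|u_t|^2 .
\end{equation}
Near a wave train with current $b$, the density $e-b\theta_x$ is coercive after a constant is added. Its integral jumps by $\pm2\pi b$ at each phase slip. One would like to pay for the jump with dissipation. This cannot be done slip by slip, since the holes $S_j$ are equilibria and they cross the origin as $j$ changes sign.

\subsection*{The Winding Density:}

In Section \ref{s.ff} we replace $\theta_x$ by a bounded density $p$, equal to $\theta_x$ wherever $u$ is close to a constant of modulus one, which satisfies
\begin{equation}\label{intro.p}
p_t-f_x=Q,\qquad \int|Q|\ud x\lesssim\int|u_t|^2+|u_{tx}|^2\ud x .
\end{equation}
The essential point is that $Q$ has no term linear in $u_t$. This requires every bounded equilibrium to be a critical point of $\int p$. We arrange it by constructing a one-form on the phase space $\C^2$ whose exterior derivative is invariant under the stationary equation. Two earlier ideas are related. Zelenyak \cite{Ze} built Lyapunov functionals for scalar equations from the stationary flow. A momentum for functions with zeros, defined modulo $\pi$, is used for the Gross-Pitaevskii equation in \cite{BGSS}.

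\subsection*{Energy Estimates, Counting Holes:}

In Section \ref{s.energy} we let $b$ be any small solution of the phase diffusion equation, and apply the relative entropy method to $e-bp$. By (\ref{intro.p}), the term $bQ$ is absorbed by the dissipation, regardless of the size of the data. For self-similar $b$ this bounds the relative energy by $t^{C\epsilon}$. Consequently there are many times at which $u$ is a wave train interrupted by well-separated holes. In Section \ref{s.conv} we restart $b$ from the true current at such a time, and choose a weight which gives all holes the same energy. This shows that their number cannot increase, and proves Theorem \ref{thm.1}. In Section \ref{s.generic} the instability of holes yields Theorem \ref{thm.2}.

\section{Preparation for Asymptotics}

The difference $u-u^\flat$ solves a semilinear heat equation with smooth, compactly supported forcing. Moreover, $s=|u|^2$ satisfies $s_t\le s_{xx}+2\lambda(s)s$, where $\lambda(s)<0$ for $s>1$. The maximum principle and standard parabolic theory give the following. The solution is global, $u-u^\flat$ is smooth for $t>0$ with values in every $H^m$, and it depends on $u_0$ in a $C^1$ manner. There is a $T_0=T_0(M)\ge1$ such that
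\begin{equation}\label{absorb}
\|u(T_0)-u^\flat\|_{H^3}\le C(M),\qquad |u|\le2\ \text{ and }\ \|u(t)\|_{C^4}\le C\quad\text{for }t\ge T_0 .
\end{equation}
We emphasize that the last constant is independent of $M$. From now on $t\ge T_0$. Differentiating (\ref{eqn}) in time gives
\begin{equation}\label{ut}
\p_t\|u_t\|_2^2\le C\|u_t\|_2^2 .
\end{equation}

\subsection{Explicit Profiles}\label{s.profiles}

Put $Z=(u,u_x)\in\C^2$, and let $X(Z)=(u_x,-\lambda(|u|^2)u)$ be the vector field of the stationary equation. We write $XG$ for the derivative of a function $G$ along $X$. Both $J$ and $H=\frac12|u_x|^2-U(|u|^2)$ are first integrals of $X$. Along a solution of (\ref{eqn}),
\begin{equation}\label{Zx}
Z_x=X(Z)+(0,u_t),\qquad J_x=\langle iu,u_t\rangle,\qquad H_x=\langle u_x,u_t\rangle .
\end{equation}
If $Y$ is an orbit of $X$ whose first component has modulus at most $3$ between $x_0$ and $x$, Gronwall's lemma gives
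\begin{equation}\label{gronwall}
|Z(x)-Y(x)|\le Ce^{C|x-x_0|}\big(|Z(x_0)-Y(x_0)|+\|u_t\|_{L^2(x_0,x)}\big).
\end{equation}

Let $h(j)$ be the value of $H$ on the wave train with current $j$. For small currents define
\[
\tau=h(J)-H,\qquad F(\rho,j)=U(\rho^2)-\frac{j^2}{2\rho^2}+h(j).
\]
Then $h'=q$ and $F=F_\rho=0$ at $\rho=r(j)$. Also $F_{\rho\rho}\ge c$ near $(1,0)$. In polar coordinates,
\begin{equation}\label{polar}
\theta_x=\frac J{\rho^2},\qquad \theta_t=\frac{J_x}{\rho^2},\qquad \rho_t=\rho_{xx}-F_\rho(\rho,J),\qquad \tau=F(\rho,J)-\tfrac12\rho_x^2 .
\end{equation}
We denote by $\cV=\{(e^{i\vartheta},0)\}$ the circle of ground states.

\begin{lemma}\label{L.ode}
Let $|j|$ be small. An orbit of $X$ with current $j$ on which $|u|>r(j)$ somewhere is unbounded. Apart from such orbits, the set $\{J=j,\ \tau=0\}$ consists of the rotations of the wave train and of one orbit $(S_j,S_j')$. The function $S_j$ is smooth in $(j,x)$, and $S_0$ is real and odd. Its modulus is even and has positive derivative for $x>0$. Moreover $|S_j(0)|\lesssim|j|$, and $r(j)-|S_j|$ and $\p_x|S_j|$ are $O(e^{-c|x|})$.
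\end{lemma}

\begin{proof}
We have $F_\rho>0$ for all $\rho>r(j)$, by convexity near $\rho=1$ and by $U'>0$ beyond. The first claim follows from $\rho_{xx}=F_\rho$. On $\{J=j,\tau=0\}$, the function $s=|u|^2$ satisfies
\[
s_x^2=8s\big(U(s)+h(j)\big)-4j^2 .
\]
The right side has a simple zero $s_0=O(j^2)$ and a nondegenerate double zero at $r(j)^2$, and is otherwise positive for $s>s_0$. This gives the stated phase portrait. We normalize $S_j(0)=-ij/y$ and $S_j'(0)=y$, where $y(j)>0$ is the smooth solution of $y^2=2h(j)+2U(j^2/y^2)$ near $\sqrt{2U(0)}$.
\end{proof}

\subsection{Modulation Equation}

In terms of the current $b=q^{-1}(k)$, equation (\ref{pde}) reads
\begin{equation}\label{mod}
q(b)_t=\omega_x,\qquad \omega:=\frac{b_x}{r(b)^2}.
\end{equation}
We measure its solutions by
\[
\beta=\|b_t\|_\infty+\|b_x\|_\infty^2,\qquad \beta_1=\|b_t\|_2,\qquad \beta_2=\big\||b_{tx}|+|b_tb_x|\big\|_2 .
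\]
By (\ref{profiles}), the derivatives of $k_\ast$ are $O(\epsilon e^{-cz^2})$. Hence $b_\ast(t,x):=j_\ast(x/\sqrt t)$ satisfies
\begin{equation}\label{bstar}
\beta\lesssim\epsilon t^{-1},\qquad \|b_x\|_2\lesssim t^{-1/4},\qquad\beta_1\lesssim t^{-3/4},\qquad\beta_2\lesssim t^{-5/4}.
\end{equation}

\begin{lemma}\label{L.mod}
Let $\|b_0\|_\infty$ be small and $\|b_0'\|_2\le d$. After an elapsed time $s>0$, the solution of (\ref{mod}) with datum $b_0$ satisfies $|b|\le\|b_0\|_\infty$ and
\[
\beta\lesssim ds^{-3/4},\qquad\|b_x\|_2\lesssim d,\qquad\beta_1\lesssim ds^{-1/2},\qquad\beta_2\lesssim ds^{-1}.
\]
\end{lemma}

\begin{proof}
Equation (\ref{pde}) is scalar and uniformly parabolic on the range of $b_0$. The maximum principle and rescaled interior estimates give the bound on $|b|$, and $|\p_x^mb|\lesssim s^{-m/2}$ for $m\le 3$. The function $\omega=D(k)k_x$ solves $\omega_t=(D(k)\omega_x)_x$. Energy estimates for $\p_x^m\omega$ with the time weight $s^m$ give $\|\p_x^m\omega\|_2\lesssim ds^{-m/2}$ for $m=0,1,2$. Now use $q'(b)b_t=\omega_x$ and $\|y\|_\infty^2\le\|y\|_2\|y_x\|_2$.
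\end{proof}

\subsection{Relevant Parameters}

The parameters are selected in the following order.
\begin{enumerate}
\item The radius $\delta_0$ and the length $\ell_0$ are fixed in Proposition \ref{P.wind}.
\item The coefficient $\delta_1$, and then the bound $\epsilon_0\ll\delta_0$ on reference currents, are fixed in Proposition \ref{P.energy} and Lemma \ref{L.profile}.
\item The exponents $\kappa_0,\kappa_1$ of Section \ref{s.conv} and the tolerance $\delta_2$ of Section \ref{s.generic} come next.
\item Then $\epsilon$ is taken small. In particular $|b_\ast|\le\epsilon_0/4$, and the exponent $\gamma=C\epsilon$ of Corollary \ref{C.growth} satisfies $\gamma\le\kappa_1/10$.
\end{enumerate}
All of these depend only on $U$. The size $M$ of the data affects only the constants $C(M)$ and the waiting times.

\section{Functional Framework: The Winding Density}\label{s.ff}

For $\delta_0>0$ let $\cU=\{Z:\operatorname{dist}(Z,\cV)<\delta_0\}$. This section is devoted to the following result.

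\begin{proposition}\label{P.wind}
There are $\ell_0<\infty$ and a rotation-invariant, compactly supported Lipschitz function $P:\C^2\to\R$, depending only on $U$, such that the following holds for all small $\delta_0$. For every solution and $t\ge T_0$, there are bounded measurable functions $p,f,Q$ with these properties.
\begin{enumerate}
\item[(i)] $p_t-f_x=Q$ in distributions, and $t\mapsto p(t,\cdot)$ is weak-$\ast$ continuous in $L^\infty$.
\item[(ii)] $|p-P(Z)|\lesssim|u_t|$ and $|f|\lesssim|Z_t|$. Where $Z\in\cU$, we have $p=P(Z)=\theta_x$ and $f=\theta_t$.
\item[(iii)] If $\Omega(t)$ is the $\ell_0$-neighborhood of $\{x:Z(t,x)\notin\cU\}$, then for almost every $t$
\begin{equation}\label{Qest}
\int_\R|Q|\ud x\lesssim\int_{\Omega(t)}|Z_t|^2\ud x .
\end{equation}
\end{enumerate}
\end{proposition}

Steps 1--4 concern only the vector field $X$. We first construct a phase which advances at a prescribed rate along all orbits near the holes, and then cut it off. Symbols introduced in the proof are local to this section.

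\subsection*{Step 1: A Neighborhood of the Holes}

Near $\cV$, the functions $(\theta,J,\rho,\rho_x)$ are coordinates on $\C^2$. By the Morse lemma, $F=\frac12\nu^2$ with $\nu(\rho,j)$ smooth and $\mu:=-\nu_\rho>0$. Put $\xi=(\nu-\rho_x)/\sqrt2$ and $\eta=(\nu+\rho_x)/\sqrt2$. By (\ref{polar}),
\[
\tau=\xi\eta,\qquad X\xi=\mu\xi,\qquad X\eta=-\mu\eta .
\]
The wave trains form the set $\{\xi=\eta=0\}$. Fix a small $\delta$, then a much smaller $j_0$, and then a much smaller $\tau_0$. Define the box
\[
\mathcal B=\{|J|<j_0,\ |\tau|<\tau_0,\ -\delta<\xi,\eta\le\delta\}.
\]
An orbit that leaves $\mathcal B$ through $\{\xi=\delta\}$ follows a rotation of $S_0$, and returns through $\{\eta=\delta\}$ after a bounded distance in $x$. Let $\mathcal T$ be the union of these arcs. It is parametrized by $J$, $\tau$, the exit value of $\theta$, and the distance traveled. The set $\cN=\mathcal B\cup\mathcal T$ is open and rotation-invariant.

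Let $\cP$ be the part of $\cN\cap\{\tau>0\}$ which lies in $\mathcal T$ or in $\{\xi,\eta>0\}$. It consists of orbits that are periodic modulo rotation. The points of $\cN$ on bounded orbits are exactly those of $\cP$, of the wave trains and of the holes. Indeed, every other orbit reaches $\nu<0$, where Lemma \ref{L.ode} applies.

\subsection*{Step 2: An Approximate Phase}

The functions in this step are smooth. We construct them for larger values of $j_0,\tau_0$ and then restrict, so that their derivatives are bounded on $\cN$.

Since $J/\rho^2=q(J)$ on wave trains, Taylor's formula gives, near $\mathcal B$,
\[
\mu^{-1}\big(J/\rho^2-q(J)\big)=\xi G_1(J,\xi)+\eta G_2(J,\eta)+\tau G_3(J,\xi,\eta).
\]
Therefore $\varphi:=\theta-\int_0^\xi G_1+\int_0^\eta G_2$ satisfies $X\varphi=q(J)+\tau\mu G_3$ there. Choose a rotation-invariant $G_4$ on $\cN$ which equals $\mu G_3$ near $\mathcal B$. Choose also a rotation-invariant $\sigma:\cN\to\R/\mathbb Z$ which vanishes near $\mathcal B$ and increases from $0$ to $1$ along each arc of $\mathcal T$. Continue $\varphi$ along the arcs by solving
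\[
X\varphi=q(J)+\tau G_4+\Theta_0(J,\tau)X\sigma .
\]
Near the end of an arc, the continuation differs from the original $\varphi$ by a constant. By symmetry this constant depends only on $(J,\tau)$. We select the smooth function $\Theta_0$ so that it vanishes modulo $2\pi$. This defines $\varphi:\cN\to\R/2\pi\mathbb Z$.

Put $\Theta(j)=\Theta_0(j,0)$, and define a first integral $J_1$ by $q(J_1)=q(J)+\tau G_4|_{\xi=\eta=0}$. The difference $\Theta_0(J,\tau)-\Theta(J_1)$ is a smooth multiple of $\tau$. Hence
\begin{equation}\label{approx}
X\varphi=q(J_1)+\Theta(J_1)X\sigma+\tau G,
\end{equation}
where $G$ is smooth, is rotation-invariant, and vanishes on the wave trains.

\subsection*{Step 3: An Exact Phase}

\begin{lemma}\label{L.phase}
There are locally Lipschitz functions $\hJ=J+O(|\tau|)$ and $\hp=\varphi+O(|\tau|)$ on $\cN$, smooth where $\tau\neq0$, with $\hJ$ and $\hp-\varphi$ rotation-invariant, such that along every orbit in $\cN$
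\begin{equation}\label{exact}
X\hJ=0,\qquad X\hp=q(\hJ)+\Theta(\hJ)X\sigma .
\end{equation}
\end{lemma}

\begin{proof}
Let $A$ be a smooth rotation-invariant function and let $\tau(Z)\ne0$. Denote by $I[A](Z)$ the signed integral of $A$ along the orbit, from a base point to $Z$. For orbits meeting $\mathcal T$ the base point is the passage through $\{\xi=\delta\}$, the most recent one in the case of $\cP$. For the remaining orbits it is the passage through $\{\xi=-\delta\}$.

The part of the integral in $\mathcal T$ is smooth with bounded derivatives. The part in $\mathcal B$ has the form
\[
\int_{\xi_0}^{\xi_1}\frac A\mu\Big(J,\xi,\frac\tau\xi\Big)\frac{\ud\xi}\xi .
\]
Its limits are among $\pm\delta$, $\tau/\delta$ and $\xi(Z)$, so they have modulus between $|\tau|/\delta$ and $\delta$. It follows that
\begin{equation}\label{Iest}
|I[A]|\lesssim\big|\log|\tau|\big|,\qquad|\nabla I[A]|\lesssim|\tau|^{-1},\qquad\text{and }\ |I[A]|\lesssim1\ \text{ if $A$ vanishes on the wave trains}.
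\end{equation}
On $\cP$ the same bounds hold for the integral $\oint A$ over one period. The period $L=\oint1$ satisfies $L\simeq|\log\tau|$.

Set $\hJ=J_1$ off $\cP$. On $\cP$ set $\hJ=J_1+\Delta$, where $\Delta$ solves
\begin{equation}\label{Delta}
L\big(q(J_1+\Delta)-q(J_1)\big)+\Theta(J_1+\Delta)-\Theta(J_1)=\tau\oint G .
\end{equation}
Since $L$ is large, the $\Delta$-derivative of the left side is comparable to $L$. There is thus a unique small solution, it is smooth, and $|\Delta|\lesssim\tau/L$. Differentiating (\ref{Delta}) and using (\ref{Iest}) gives
\[
L|\nabla\Delta|\lesssim|\Delta|\big(L+|\nabla L|\big)+\Big|\oint G\Big|+\tau\Big|\nabla\oint G\Big|\lesssim1 .
\]
Now define $R=0$ on $\{\tau=0\}$, and elsewhere
\[
R=\tau I[G]+\big(q(J_1)-q(\hJ)\big)I[1]+\big(\Theta(J_1)-\Theta(\hJ)\big)I[X\sigma].
\]
By (\ref{Delta}), $R$ has no jump across $\{\xi=\delta\}\cap\cP$, and is smooth there. The last two coefficients vanish off $\cP$. On $\cP$ they are $O(\tau/L)$, with gradients $O(1/L)$. Hence (\ref{Iest}) gives $|R|\lesssim|\tau|$ and $|\nabla R|\lesssim1$.

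Thus $R$ and $\hJ$ are continuous, and have bounded gradients off the finitely many hypersurfaces which form $\{\tau=0\}$. They are therefore locally Lipschitz. By (\ref{approx}), $\hp=\varphi-R$ satisfies (\ref{exact}).
\end{proof}

\subsection*{Step 4: Cutting Off the Phase}

For a finite sum $\alpha=\sum A_l\ud B_l$ and a function $K$, define
\[
\cD(\alpha,K)=\sum\big(XB_l\ud A_l-XA_l\ud B_l\big)-\mathrm dK .
\]
This will be the part of $Q$ which is linear in $Z_t$. We look for a compactly supported pair which equals $(\mathrm d\theta,0)$ near $\cV$, and for which $\cD$ vanishes near all bounded orbits.

\textit{Cutoff in the current.} Choose $a\in C_c^\infty(-j_0/4,j_0/4)$, equal to $1$ near $0$, with
\[
\int_{j<0}aq'=\int_{j>0}aq'=\int a\Theta'=0 .
\]
This is possible because the test functions equal to $1$ near $0$ form an affine space which is dense in $L^2(-j_0/4,j_0/4)$. Its image under these three functionals is a dense affine subspace of a linear subspace of $\R^3$, and so contains $0$. Put $a_0(j)=\int_{-\infty}^jqa'$ and $a_1(j)=\int_{-\infty}^j\Theta a'$. Integration by parts shows that both are supported in $(-j_0/4,j_0/4)$, and that $a_0=0$ near $0$. Let
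\[
\alpha_0=a(\hJ)\ud\hp-a_1(\hJ)\ud\sigma,\qquad K_0=a_0(\hJ).
\]
These vanish for $|J|\ge j_0/2$. By (\ref{exact}),
\begin{equation}\label{D0}
\cD(\alpha_0,K_0)=\big[(q+\Theta X\sigma)a'-a_1'X\sigma-a_0'\big]\ud\hJ=0 .
\end{equation}

\textit{Cutoff in the period.} Take $L_0$ so large that $L\ge L_0$ implies $\tau<\tau_0/2$. Let $\chi=\chi(L)$ be smooth, with $\chi=0$ for $L\le L_0$ and $\chi=1$ for $L\ge2L_0$. On $\cP$, the map $\psi=I[1]/L\in\R/\mathbb Z$ is smooth and $X\psi=1/L$. The difference $\varsigma=\sigma-\psi$ lifts to a smooth real function. Put
\[
E_0=(aq-a_0)(\hJ),\qquad E_1=(a\Theta-a_1)(\hJ),\qquad E=E_0L+E_1 ,
\]
and define on $\cP$
\[
\alpha_1=\chi\alpha_0+\chi'E_1\varsigma\ud L-\chi'EL\ud\psi,\qquad K_1=\chi K_0-\chi'E .
\]
On $\cN\setminus\cP$ set $(\alpha_1,K_1)=(\alpha_0,K_0)$. The two definitions agree for small $\tau>0$. Since $\alpha_0(X)-K_0=E_0+E_1X\sigma=E/L+E_1X\varsigma$, we compute
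\begin{align*}
\cD(\chi\alpha_0,\chi K_0)&=\big(E/L+E_1X\varsigma\big)\chi'\ud L,\\
\cD(\chi'E_1\varsigma\ud L,0)&=-E_1(X\varsigma)\chi'\ud L,\\
\cD(-\chi'EL\ud\psi,-\chi'E)&=-L^{-1}\mathrm d(\chi'EL)+\mathrm d(\chi'E)=-(E/L)\chi'\ud L .
\end{align*}
The sum is zero. Hence $\cD(\alpha_1,K_1)=0$ on $\cN$.

\textit{Cutoff on unbounded orbits.} The points of $\cN$ which lie on bounded orbits and have $|J|\le j_0/2$, $\tau\le\tau_0/2$ form a compact set. Let $\zeta\in C_c^\infty(\cN)$ equal $1$ near this set. Let $\zeta_1$ be supported in the interior of $\mathcal B$ and equal $1$ near $\cV$. Take both rotation-invariant. As $\hp-\theta$ is real-valued on $\mathcal B$, we may define on all of $\C^2$
\[
\alpha=\zeta\alpha_1-\mathrm d\big(\zeta_1(\hp-\theta)\big),\qquad K=\zeta K_1 .
\]
Near $\cV$ we have $(\alpha,K)=(\mathrm d\theta,0)$. The exact term does not contribute to $\cD$. Hence $\cD(\alpha,K)$ vanishes outside the compact set $\mathcal Z=\operatorname{supp}\mathrm d\zeta\cap\operatorname{supp}(\alpha_1,K_1)$. By the choice of $\zeta$, no point of $\mathcal Z$ lies on a bounded orbit.

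\subsection*{Step 5: The Balance Law}

\begin{proof}[Proof of Proposition \ref{P.wind}]
Take $\delta_0$ so small that $(\alpha,K)=(\mathrm d\theta,0)$ on $\cU$ and $\cU\cap\mathcal Z=\emptyset$. Write $\alpha=\sum A_l\ud B_l$ as above. The functions $A_l$, $B_l$, $XB_l$ and $K$ are Lipschitz near the support of the term in which they occur, with local lifts for the angles. Define
\[
P=\sum A_lXB_l-K,\qquad p=\sum A_l(Z)\,\p_x[B_l(Z)]-K(Z),\qquad f=\sum A_l(Z)\,\p_t[B_l(Z)].
\]
If $B$ is Lipschitz and differentiable along $X$, then (\ref{Zx}) gives
\begin{equation}\label{chain}
\p_x[B(Z)]=(XB)(Z)+O(|u_t|)
\end{equation}
wherever the left side exists. This proves (ii). The weak-$\ast$ continuity of $p$ follows because $A_l(Z)$, $B_l(Z)$ and $K(Z)$ are Lipschitz in $(t,x)$.

Lipschitz functions of $(t,x)$ satisfy $(AB_x)_t-(AB_t)_x=A_tB_x-A_xB_t$ in distributions. So (i) holds, and by (\ref{chain}),
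\[
Q=\sum\Big(XB_l\,\p_t[A_l(Z)]-XA_l\,\p_t[B_l(Z)]\Big)-\p_t[K(Z)]+O(|u_t||Z_t|).
\]
The explicit terms are $\cD(\alpha,K)$ with $\mathrm d$ replaced by $\p_t$. They vanish almost everywhere on $\{Z\notin\mathcal Z\}$. This includes the set $\{\tau=0\}$, because (\ref{D0}) uses only the chain rule for smooth functions of the Lipschitz function $\hJ(Z)$. Also $Q=0$ where $Z\in\cU$. Therefore
\[
|Q|\lesssim|Z_t|^2\,1_{\{Z\notin\cU\}}+|Z_t|\,1_{\{Z\in\mathcal Z\}} .
\]
By compactness, there is an $\ell_0$ such that every orbit through $\mathcal Z$ reaches $|u|=3$ within distance $\ell_0$. Our solution has $|u|\le2$. Hence (\ref{gronwall}) shows that
\[
Z(t,x)\in\mathcal Z\quad\Longrightarrow\quad\int_{x-\ell_0}^{x+\ell_0}|u_t|^2\ge c .
\]
By Fubini's theorem, the measure of $\{x:Z\in\mathcal Z\}$ is at most $C\int_\Omega|u_t|^2$. Since $|Z_t|\le1+|Z_t|^2$, we obtain (\ref{Qest}).
\end{proof}

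We now fix $\delta_0$, so small that on $\cU$ also $|u|>3/4$ and $(\rho,J)$ lies well inside the region where $F_{\rho\rho}\ge c$.

\section{Energy Estimates}\label{s.energy}

A \textit{reference flow} on $[t_0,t_1]$, $t_0\ge T_0$, is a smooth solution $b$ of (\ref{mod}) with $|b|\le\epsilon_0$ and $\beta\le1$, for which $\|b-b_\ast\|_2$, $\|b_x\|_2$, $\beta_1$ and $\beta_2$ are bounded. Given one, set
\[
g=e-bp+h(b),\qquad m=|u_x-iq(b)u|^2+\big(|u|-r(b)\big)^2,\qquad v=u_t-i\omega u .
\]
Let $w(x)$ be a weight with $\frac12\le w\le2$ and $\iota:=\|w'\|_\infty\le1$, and put
\[
\cE(t)=\int w\big(g+\delta_1|v|^2\big)\ud x .
\]
Our aim is the following estimate. No smallness of $\cE$ is required.

\begin{proposition}\label{P.energy}
For suitable $\delta_1,\epsilon_0>0$ we have $g\simeq m$, the function $\cE$ is absolutely continuous, and
\begin{equation}\label{Eest}
\cE'+c\|v\|_{H^1}^2\le C\Big[(\beta+\iota^2)\cE+\big(\beta_2+\iota\|b_x\|_2\big)\cE^{1/2}+\beta_1^2+\beta_2^2\Big].
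\end{equation}
\end{proposition}

When $k_+=k_-$, we may take $b$ constant and $w=1$. The right side then vanishes, and $\cE$ is a coercive Lyapunov functional.

\subsection*{Step 6: Coercivity}

Where $Z\in\cU$ we have $p=J/\rho^2$, and so
\begin{equation}\label{gU}
g=\tfrac12\rho_x^2+\frac{(J-b)^2}{2\rho^2}+F(\rho,b)\simeq\rho_x^2+(J-b)^2+(\rho-r(b))^2\simeq m .
\end{equation}
Where $\operatorname{dist}(Z,\cV)\ge\delta_0/2$, we have $e\ge c$ and $|p|\le C$. For small $\epsilon_0$, it follows that $g\simeq m\simeq1$ there. Since $|Z_x|\le C$, each point with $Z\notin\cU$ is the center of an interval of fixed length on which $m\ge c$. A covering argument gives
\begin{equation}\label{Omega}
|\Omega(t)|\lesssim\int m\ud x .
\end{equation}

\subsection*{Step 7: Estimate of $g$}

We use repeatedly that $|\omega|\lesssim|b_x|$, that $\omega_x=q'(b)b_t$, and that
\begin{equation}\label{Zt}
|Z_t|\lesssim|v|+|v_x|+|b_x|+|b_t| .
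\end{equation}
Let $Y$ be a smooth function on $\C^2$ which equals $\rho_x$ on $\cU$, and put $K(b)=-2b/\big(r(b)^3F_{\rho\rho}(r(b),b)\big)$. By (\ref{energy}), Proposition \ref{P.wind} and $h'=q$,
\begin{equation}\label{gt}
g_t+|v|^2=\mathcal F_x-bQ+\mathcal R,
\end{equation}
where
\begin{align*}
\mathcal F&=\langle u_x,u_t\rangle-bf-\omega(J-b)-b_tK(b)Y,\\
\mathcal R&=\Big[|v|^2-|u_t|^2+b_xf+\omega(J-b)_x\Big]-b_t\Big[p-q(b)-q'(b)(J-b)-K(b)Y_x\Big]+\big(b_tK(b)\big)_xY .
\end{align*}
We claim that
\begin{align}\label{Fest}
|\mathcal F|&\lesssim m^{1/2}\big(|v|+|v_x|+|b_x|+|b_t|\big),\\ \label{Rest}
|\mathcal R|&\lesssim\beta m+|b_x|m^{1/2}\big(|v|+|v_x|\big)+|b_t||v|+\big(|b_{tx}|+|b_tb_x|\big)m^{1/2}.
\end{align}
Where $Z\notin\cU$ we have $m\simeq1$. Both bounds then follow term by term from (\ref{Zt}) and the boundedness of $p$, $Y$ and $Y_x$.

Suppose that $Z\in\cU$. Then $\langle u_x,u_t\rangle-bf=\rho_x\rho_t+(J-b)\theta_t$, which gives (\ref{Fest}). Next, by (\ref{polar}),
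\[
|v|^2-|u_t|^2=\rho^2(\omega^2-2\omega\theta_t),\qquad b_xf=r(b)^2\omega\theta_t,\qquad(J-b)_x=\rho^2\theta_t-r(b)^2\omega .
\]
The first bracket in $\mathcal R$ is therefore
\[
-\omega\big(\rho^2-r(b)^2\big)(\theta_t-\omega)=O\big(|b_x|m^{1/2}|v|\big).
\]
Since $Y_x=\rho_{xx}=F_\rho(\rho,J)+\rho_t$, the second bracket equals
\[
\Big\{\frac J{\rho^2}-q(b)-q'(b)(J-b)-K(b)F_\rho(\rho,J)\Big\}-K(b)\rho_t .
\]
Regard the expression in braces as a function of $(\rho,J)$. Along the curve $\rho=r(J)$ it is $O((J-b)^2)$. Its $\rho$-derivative at $(r(b),b)$ is zero by the choice of $K$. So it vanishes to second order at that point, and is $O(m)$. As $|\rho_t|\le|v|$ and $|Y|\lesssim m^{1/2}$, (\ref{Rest}) follows.

The phase slips enter only through $bQ$. By (\ref{Qest}), (\ref{Zt}) and (\ref{Omega}),
\begin{equation}\label{bQ}
\int|bQ|\ud x\le C\epsilon_0\Big(\|v\|_{H^1}^2+\beta\int m\ud x\Big).
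\end{equation}
Thus $g$, $\mathcal F$, $bQ$ and $\mathcal R$ are integrable, and we may integrate (\ref{gt}) against $w$. This yields
\begin{equation}\label{gint}
\p_t\int wg+\tfrac12\|v\|_2^2\le C\epsilon_0\|v\|_{H^1}^2+C\Big[\beta\cE+\big((\beta^{1/2}+\iota)\cE^{1/2}+\beta_1\big)\|v\|_{H^1}+\big(\beta_2+\iota\|b_x\|_2+\iota\beta_1\big)\cE^{1/2}\Big].
\end{equation}

\subsection*{Step 8: Estimate of $v$}

\begin{proof}[Proof of Proposition \ref{P.energy}]
Write $W(u)=U(|u|^2)$ for $u\in\C=\R^2$. Both $u_t$ and $iu$ solve the linearization of (\ref{eqn}). Hence
\[
v_t-v_{xx}+\nabla^2W(u)v=-i(\omega_t-\omega_{xx})u+2i\omega_xu_x .
\]
By (\ref{mod}), the right side has $L^2$ norm $O(\beta_1+\beta_2)$. Applying the multiplier $wv$ gives
\[
\p_t\int w|v|^2+\tfrac12\|v_x\|_2^2\le C_1\|v\|_2^2+C(\beta_1^2+\beta_2^2).
\]
Multiply by $\delta_1=1/(4C_1)$ and add (\ref{gint}). The left side now controls $\|v\|_{H^1}^2$. Take $\epsilon_0$ small enough to absorb the first term on the right of (\ref{gint}). Young's inequality gives (\ref{Eest}).
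\end{proof}

We write $\cE_\ast,v_\ast,\omega_\ast,m_\ast$ for the quantities belonging to $b=b_\ast$ and $w=1$.

\begin{corollary}\label{C.growth}
With $\gamma=C\epsilon$, we have for $t\ge T_0$
\begin{equation}\label{growth}
\cE_\ast(t)+\int_{T_0}^t\|v_\ast\|_{H^1}^2\ud s\le C(M)t^\gamma,\qquad\|u_t-v_\ast\|_2\lesssim t^{-1/4}.
\end{equation}
\end{corollary}

\begin{proof}
By (\ref{bstar}) and (\ref{Eest}), $\cE_\ast'+c\|v_\ast\|_{H^1}^2\le\gamma t^{-1}\cE_\ast+Ct^{-5/4}(1+\cE_\ast)$. By (\ref{absorb}), $\cE_\ast(T_0)\le C(M)$. Apply Gronwall's lemma. The second estimate follows from (\ref{bstar}).
\end{proof}

\section{Asymptotic Convergence}\label{s.conv}

In this section we prove Theorem \ref{thm.1}. Let $N(t)$ be the number of components of $\{x:|u(t,x)|<\frac12\}$. Estimate (\ref{growth}) still allows this number to grow, and our main task is to exclude that.

\subsection*{Step 9: Almost Stationary Profiles}

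\begin{lemma}\label{L.profile}
If $\epsilon_0$ is small, there are $d_0,c_0,\kappa_0>0$ with the following property. Suppose that at some time $t\ge T_0$
\[
\|J\|_\infty\le\epsilon_0/2,\qquad\|u_t\|_2+\|\tau\|_\infty\le d\le d_0 ,
\]
and put $\ell=c_0\log(1/d)$. Then $\frac12$ is a regular value of $|u(t,\cdot)|$, and $N(t)\lesssim\cE_\ast(t)$. There are $N(t)$ disjoint intervals $I_l=[x_l-\ell,x_l+\ell]$ and phases $\vartheta_l$ such that
\begin{equation}\label{core}
\big|Z-e^{i\vartheta_l}(S_j,S_j')(x-x_l)\big|\le d^{1/2}\quad\text{on }I_l,\qquad\text{whenever }|j-J(x_l)|\le d .
\end{equation}
On the complement $O$ of these intervals, $Z\in\cU$, and $\varrho:=\rho-r(J)$ satisfies
\begin{equation}\label{outer}
\int_O(\rho_x^2+\varrho^2)\ud x+\sup_O(\rho_x^2+\varrho^2)\lesssim\|u_t\|_2^2+N(t)d^{\kappa_0}.
\end{equation}
\end{lemma}

\begin{proof}
The differentials of $J$ and $\tau$ are independent on $\{J=\tau=0\}\setminus\cV$. Indeed, $Z\neq0$ there, so dependence would mean that $X(Z)$ is a real multiple of $iZ$. Together with $J=0$ this forces $u_x=0$, and then $\tau=0$ gives $Z\in\cV$.

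Let $Z(x_0)\notin\cU$. By compactness and the implicit function theorem, for small $\epsilon_0,d_0$ there is a point within $Cd$ of $Z(x_0)$ which has the same current and has $\tau=0$. It lies at distance at least $\delta_0/2$ from $\cV$, so it is not on a wave train. If it were on an unbounded orbit, that orbit would reach $|u|=3$ within a bounded distance, contrary to (\ref{gronwall}). By Lemma \ref{L.ode}, it lies on a hole whose center $x'$ satisfies $|x'-x_0|\le C$. For small $c_0$ and $d_0$, (\ref{gronwall}) gives the bound (\ref{core}) on the larger interval $|x-x'|\le3\ell$. In particular, $Z\in\cU$ for $C\le|x-x'|\le3\ell$.

The bounded set $\{x:Z\notin\cU\}$ thus splits into finitely many clusters of bounded diameter, with centers more than $2\ell$ apart. Take one center $x_l$ for each. By Lemma \ref{L.ode} and (\ref{core}), $|u|$ crosses $\frac12$ exactly twice in $I_l$, transversally. So there are $N(t)$ clusters. Each contributes at least $c$ to $\cE_\ast$, by Step 6.

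On each component of $O$, multiply $\rho_t=\rho_{xx}-F_\rho(\rho,J)$ by $\varrho$ and integrate by parts. We have $F_\rho\varrho\ge c\varrho^2$ and $\varrho_x=\rho_x+O(|u_t|)$. At finite endpoints $|\rho_x|+|\varrho|\lesssim d^{1/2}+e^{-c\ell}$, and both functions vanish at infinity. This proves the integral bound in (\ref{outer}). The uniform bound follows from it, since $|\rho_{xx}|+|\varrho_x|\lesssim|\rho_x|+|\varrho|+|u_t|$.
\end{proof}

\begin{lemma}\label{L.quiet}
Let $2\gamma\le a\le\frac15$. If $t$ is large, depending on $M$ and $a$, and $\|u_t(t)\|_2\le t^{-a}$, then
\[
\|u_t\|_2+\|J-b_\ast\|_\infty+\|\tau\|_\infty\le t^{-a/3}.
\]
In particular, Lemma \ref{L.profile} applies with $d=t^{-a/3}$.
\end{lemma}

\begin{proof}
We have $|J-b_\ast|\lesssim m_\ast^{1/2}$. By (\ref{Zx}) and (\ref{growth}),
\[
\|J-b_\ast\|_\infty^2\le\|J-b_\ast\|_2\|(J-b_\ast)_x\|_2\le C(M)t^{\gamma/2-a}\le C(M)t^{-3a/4}.
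\]
So $|J|\le\epsilon_0/2$, and $\tau$ is defined everywhere. It vanishes at infinity, and $\tau_x=-\langle u_x-iq(J)u,u_t\rangle=O(m_\ast^{1/2}|u_t|)$. Hence $\|\tau\|_\infty\le C(M)t^{\gamma/2-a}$.
\end{proof}

Call $t$ \textit{quiet} if $\|u_t(t)\|_2\le t^{-1/5}$. For $t$ large in terms of $M$,
\begin{equation}\label{gaps}
\text{the interval }[t,t+\sqrt t]\text{ contains a quiet time.}
\end{equation}
Otherwise $\|v_\ast\|_2\gtrsim t^{-1/5}$ on this interval, and (\ref{growth}) would give $t^{1/10}\le C(M)t^\gamma$.

\subsection*{Step 10: Counting Holes}

The relative energy of a hole is
\[
\Gamma(j)=\int\big[e-jP+h(j)\big](S_j,S_j')\ud x .
\]
It is positive, as in Step 6. It is also Lipschitz in $j$. This is clear for the integral over a fixed interval $[-C,C]$. On the two tails the integrand is $\rho_x^2$, by (\ref{gU}) and $\tau=0$. They therefore contribute $2\int_{|S_j(C)|}^{r(j)}\sqrt{2F(\rho,j)}\ud\rho$, which is smooth in $j$ by the Morse lemma.

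\begin{proposition}\label{P.count}
There is a $\kappa_1\in(0,\frac1{20})$, depending only on $U$, such that the following holds if $\gamma\le\kappa_1/10$. Put $a=\kappa_1/5$. There is a $T_1=T_1(M)$ such that any two quiet times with $T_1\le t_0<t_1\le t_0+3\sqrt{t_0}$ satisfy $N(t_1)\le N(t_0)$. In case of equality,
\[
\|u_t(t)\|_2\le t^{-a}\qquad\text{for }t_0+1\le t\le t_1 .
\]
\end{proposition}

\begin{proof}
Let $b$ solve (\ref{mod}) with $b(t_0-1,\cdot)=J(t_0,\cdot)$, and take
\[
w(x)=\frac{\Gamma(0)}{\Gamma(b_\ast(t_0,x))}.
\]
For small $\epsilon$ this is an admissible weight, and $\iota\lesssim t_0^{-1/2}$. Since $\|J_x(t_0)\|_2\lesssim t_0^{-1/5}$, Lemmas \ref{L.mod} and \ref{L.quiet} show that $b$ is a reference flow on $[t_0,t_1]$, with
\begin{equation}\label{restart}
\int_{t_0-1}^{t_1}\beta\ud t\lesssim t_0^{-1/5+1/8}=t_0^{-3/40},\qquad\|b(t_0)-J(t_0)\|_2+\sup_t\|b_x\|_2\lesssim t_0^{-1/5}.
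\end{equation}
The other coefficients in (\ref{Eest}) have integrals $O(t_0^{-1/5}\log t_0)$ over $[t_0,t_1]$. By Gronwall's lemma,
\begin{equation}\label{E01}
\cE(t_1)+c\int_{t_0}^{t_1}\|v\|_2^2\ud t\le\cE(t_0)+Ct_0^{-3/40}\big(1+\cE(t_0)\big).
\end{equation}

We evaluate $\cE$ at $t\in\{t_0,t_1\}$ using Lemma \ref{L.profile} with $d=t^{-1/15}$. By Lemma \ref{L.quiet} and (\ref{restart}), the functions $J(t)$, $b(t)$ and $b_\ast(t_0)$ differ uniformly by $O(d)$. On $I_l$ they are all within $O(d)$ of $j_l:=J(t,x_l)$. Since $P$ and $\Gamma$ are Lipschitz and $p=P(Z)+O(|u_t|)$, (\ref{core}) gives
\[
\int_{I_l}wg\ud x=\frac{\Gamma(0)}{\Gamma(j_l)}\,\Gamma(j_l)+O\big(\ell d^{1/2}+e^{-c\ell}\big)=\Gamma(0)+O(t_0^{-\kappa_1})
\]
for a small $\kappa_1$ which depends only on $U$. At time $t_1$ we discard the remaining, nonnegative, part of $\cE$. At time $t_0$ we have $g\lesssim\rho_x^2+\varrho^2+(J-b)^2$ on $O$, and $\|v\|_2\lesssim t_0^{-1/5}$. By (\ref{outer}) and (\ref{restart}), and after decreasing $\kappa_1$, the remaining part of $\cE(t_0)$ is $O((1+N(t_0))t_0^{-\kappa_1})$.

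Insert these bounds into (\ref{E01}), and use $N(t_0)+N(t_1)\le C(M)t_0^\gamma$. We obtain
\[
\Gamma(0)N(t_1)+c\int_{t_0}^{t_1}\|v\|_2^2\ud t\le\Gamma(0)N(t_0)+C(M)t_0^{-\kappa_1/2}.
\]
Since $N$ is an integer, $N(t_1)\le N(t_0)$ once $T_1$ is large. In case of equality, (\ref{ut}) and (\ref{restart}) give
\[
\|u_t(t)\|_2^2\lesssim\int_{t-1}^t\big(\|v\|_2^2+\|b_x\|_2^2\big)\ud s\le C(M)t_0^{-\kappa_1/2}.
\]
This is the last claim, after increasing $T_1$.
\end{proof}

We take $T_1(M)$ so large that (\ref{gaps}), and Lemma \ref{L.quiet} with this $a$, also hold for $t\ge T_1$.

\begin{proof}[Proof of Theorem \ref{thm.1}]
By (\ref{gaps}), any two quiet times after $T_1$ are joined by a finite chain of quiet times to which Proposition \ref{P.count} applies. So $N(t)$ is nonincreasing along the quiet times after $T_1$. Let $N(u_0)$ be its final value, attained at a quiet time $T_2\ge T_1$.

Given $t\ge2T_2$, choose quiet times $t_0\in[t-1-\sqrt t,t-1]$ and $t_1\in[t,t+\sqrt t]$. Then $N(t_0)=N(t_1)$, and hence
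\begin{equation}\label{final}
\|u_t(t)\|_2\le t^{-a}\qquad\text{for all }t\ge2T_2 .
\end{equation}
Lemmas \ref{L.quiet} and \ref{L.profile} now apply at all of these times, with $d=t^{-a/3}$. Since $\frac12$ remains a regular value of $|u|$, the function $N(t)$ is locally constant, and so equals $N(u_0)$. For small $\kappa$ and large $t$, Lemma \ref{L.quiet} gives (\ref{main.a}), and (\ref{core}) gives (\ref{main.b}). The left side of (\ref{main.c}) is $O(|\rho_x|+|\varrho|+|J-b_\ast|)$, so (\ref{main.c}) follows from (\ref{outer}).
\end{proof}

\section{Generic Data}\label{s.generic}

We now prove Theorem \ref{thm.2}.

\subsection*{Step 11: Semicontinuity}

Fix $u_0$, and let $M$ be a common bound for the data in a neighborhood of it. Take $T\ge T_1(M)$ so large that (\ref{final}) holds for $t\ge T$. By continuous dependence and transversality, the solution $\tilde u$ of every nearby datum $\tilde u_0$ has the count $N(u_0)$ throughout $[T,2T]$. This interval contains a quiet time of $\tilde u$. Hence
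\begin{equation}\label{usc}
N(\tilde u_0)\le N(u_0),\qquad\text{and equality implies }\ \|\tilde u_t(t)\|_2\le t^{-a}\ \text{ for }t\ge4T .
\end{equation}
In particular, $\cX_0$ is open.

\subsection*{Step 12: Instability of Holes}

The operator $\cL_0=\p_x^2-\nabla^2W(S_0)$ is self-adjoint on $L^2(\R,\R^2)$, with essential spectrum $(-\infty,0]$. It has a positive eigenvalue. To see this, note that on imaginary functions it acts as $\p_x^2+\lambda(S_0^2)$, which annihilates $S_0$. Let $\chi$ be a cutoff equal to $1$ near $0$. For small $s>0$, the quadratic form of this operator at $|S_0|\chi(\cdot/R)+s\chi$ tends to $4sS_0'(0)+O(s^2)>0$ as $R\to\infty$.

Fix $\Lambda_1>0$ in the resolvent set of $\cL_0$, below its largest eigenvalue.

\begin{lemma}\label{L.gap}
There are $\delta_2,c_2>0$ with the following property. Let $B(x)$ be a symmetric matrix function. Suppose that on each interval of length $1/\delta_2$ it is within $\delta_2$ of $\nabla^2W(e^{i\vartheta}S_0(\cdot-x_0))$, for some $\vartheta$ and $x_0$ depending on the interval. Then $\cL=\p_x^2-B$ satisfies
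\[
\|(\cL-\Lambda_1)y\|_2\ge c_2\|y\|_2\qquad\text{for all }y\in H^2 .
\]
If, on one such interval, $x_0$ is the midpoint, then $\int\langle\cL y,y\rangle>\Lambda_1\|y\|_2^2$ for some $y\in H^2$.
\end{lemma}

\begin{proof}
We have $\|(\cL_0-\Lambda_1)y\|_2\ge c\|y\|_{H^1}$, and the same holds after rotation and translation. Choose a partition $\sum\chi_l^2=1$ with bounded overlap, with supports of length at most $1/\delta_2$, and with $|\chi_l'|+|\chi_l''|\lesssim\delta_2$. Then
\[
c\|\chi_ly\|_{H^1}\le\|\chi_l(\cL-\Lambda_1)y\|_2+C\delta_2\|y\|_{H^1(\operatorname{supp}\chi_l)} .
\]
Square, sum, and take $\delta_2$ small. For the last claim, cut off a top eigenfunction of $\cL_0$.
\end{proof}

Suppose that $\cX_0$ misses a nonempty open set, and choose $u_0$ in that set with $N(u_0)$ minimal. By (\ref{usc}), $N$ is constant and positive near $u_0$, and all nearby solutions satisfy $\|\tilde u_t\|_2\le t^{-a}$ after a common time $T_3$. We are free to increase $T_3$.

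By Lemmas \ref{L.ode} and \ref{L.profile}, if $\epsilon$ is small and $t$ is large, then $Z(t,x)$ is everywhere as close as we wish to the union of the rotations of the orbit of $S_0$. By (\ref{gronwall}), $\nabla^2W(u(t))$ then satisfies both hypotheses of Lemma \ref{L.gap} for $t\ge T_3$, with error at most $\delta_2/2$. The required smallness of $\epsilon$ depends only on $U$.

The linearized flow along $u$, from time $0$ to time $T_3$, has dense range in $H^1$. Indeed, a functional annihilating the range is the terminal value of a solution of the adjoint equation which vanishes at $t=0$. That solution is zero, by backward uniqueness for the heat equation with bounded potential \cite{LM}. Hence there is a $y_0\in H^1$ whose linearized evolution has Rayleigh quotient greater than $\Lambda_1$ for $\p_x^2-\nabla^2W(u(T_3))$.

Let $\tilde u$ have datum $u_0+sy_0$ with $s>0$ small, and put $y=\tilde u-u$. Then
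\[
y_t=\cL y,\qquad\cL=\p_x^2-B,\qquad B=\int_0^1\nabla^2W(u+s'y)\ud s' .
\]
The quotient $\Lambda(t)=\|y\|_2^{-2}\int\langle\cL y,y\rangle$ satisfies $\Lambda(T_3)>\Lambda_1$. As in the classical Dirichlet quotient argument,
\begin{equation}\label{quot}
\p_t\|y\|_2=\Lambda\|y\|_2,\qquad\Lambda'\ge2\frac{\|(\cL-\Lambda)y\|_2^2}{\|y\|_2^2}-\|B_t\|_\infty .
\end{equation}
As long as $\Lambda\ge\Lambda_1$, we have
\begin{equation}\label{ysmall}
\Lambda_1\|y\|_2\le\|y_t\|_2\le\|u_t\|_2+\|\tilde u_t\|_2\le2t^{-a}.
\end{equation}
Interpolation with (\ref{absorb}) then shows that $\|y\|_\infty$ and $\|B_t\|_\infty$ are as small as we wish, provided $T_3$ is large. So Lemma \ref{L.gap} applies to $B$. At a first time with $\Lambda=\Lambda_1$, (\ref{quot}) would give $\Lambda'\ge c_2^2>0$, which is impossible. Thus $\Lambda>\Lambda_1$ forever and $\|y\|_2$ grows exponentially, contradicting (\ref{ysmall}). Therefore $\cX_0$ is dense.

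\subsection*{Step 13: The Asymptotic Phase}

Let $u_0\in\cX_0$. Constants may now depend on $u_0$. For $t\ge T$, with $T$ large, Lemma \ref{L.profile} gives $Z\in\cU$ everywhere, and
\begin{equation}\label{vr1}
\|\rho_x\|_2+\|\varrho\|_2\lesssim\|u_t\|_2\le t^{-a}.
\end{equation}
In particular $u$ has no zeros. Let $\theta_\ast=\sqrt t\,\Phi_\ast(x/\sqrt t)$. Then $\p_x\theta_\ast=q(b_\ast)$, $\p_t\theta_\ast=\omega_\ast$, and $\theta_\ast-k_\pm x\to0$ as $x\to\pm\infty$. Choose the continuous phase $\theta$ so that $\phi=\theta-\theta_\ast$ tends to $\phi_-$ at $-\infty$. At $+\infty$ it tends to $\phi_++2\pi n$, for an integer $n$ independent of $t$.

Let $\tilde D(t,x)$ be the mean of $D$ between $q(b_\ast)$ and $q(J)$. By (\ref{main.a}), $\tilde D-D(k_\ast(x/\sqrt t))\to0$ uniformly in $x$. From (\ref{polar}) we obtain
\begin{equation}\label{phi}
\phi_t=(\tilde D\phi_x)_x+\p_xR_1+R_0,\qquad R_1=\tilde D\Big(q(J)-\frac J{\rho^2}\Big),\qquad R_0=J_x\Big(\frac1{\rho^2}-\frac1{r(J)^2}\Big).
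\end{equation}
Here $\|R_1\|_2\lesssim\|\varrho\|_2$ and $\|R_0\|_1\lesssim\|u_t\|_2\|\varrho\|_2$.

We need a better bound on $\varrho$. Multiplying $\varrho_{xx}-F_\rho(\rho,J)=\rho_t-r(J)_{xx}$ by $\varrho$ gives $\|\varrho\|_2\lesssim\|v_\ast\|_2+\|r(J)_{xx}\|_2$. Since $J_x=\langle iu,v_\ast\rangle+\rho^2\omega_\ast$,
\[
|r(J)_{xx}|\lesssim|v_\ast|+|\p_xv_\ast|+|\p_x\omega_\ast|+\omega_\ast^2+|\omega_\ast\rho_x| .
\]
Using (\ref{bstar}), (\ref{vr1}) and (\ref{growth}), we conclude that
\begin{equation}\label{vr2}
\|\varrho\|_2\lesssim\|v_\ast\|_{H^1}+t^{-3/4},\qquad\int_T^t\|\varrho\|_2^2\ud s\lesssim t^\gamma .
\end{equation}

Let $\mathcal G(t,x;s,y)$ be the fundamental solution of $\p_t-\p_x\tilde D\p_x$. It has mass one, and $0\le\mathcal G\lesssim(t-s)^{-1/2}e^{-c(x-y)^2/(t-s)}$ by \cite{Ar}. The energy identity in $(s,y)$ gives the first of the following bounds, and a dyadic summation gives the second:
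\[
\int_T^{t-R}\|\p_y\mathcal G\|_2^2\ud s\lesssim R^{-1/2},\qquad\int_{t-R}^t\|\p_y\mathcal G\|_2\ud s\lesssim R^{1/4}.
\]
Split the Duhamel integral for (\ref{phi}) at $s=t-R$, with $R=t^{2a}$. By (\ref{vr1}), the later part is bounded by a constant times
\[
R^{1/4}t^{-a}+R^{1/2}t^{-2a}.
\]
By (\ref{vr2}), (\ref{growth}) and Cauchy-Schwarz, the earlier part is bounded by a constant times
\[
R^{-1/4}t^{\gamma/2}+R^{-1/2}t^\gamma+t^{\gamma/2}\Big(\int_T^{t-R}\frac{\ud s}{(t-s)\sqrt s}\Big)^{1/2}.
\]
All five terms tend to zero, because $\gamma\le a/2$. Thus $\phi-\phi^h\to0$ uniformly, where $\phi^h$ solves $\phi^h_t=(\tilde D\phi^h_x)_x$ with $\phi^h(T)=\phi(T)$.

Consider the bounded functions $\phi^h(L^2t,Lx)$ as $L\to\infty$. By Nash's H\"older estimate \cite{Na} and the local energy inequality, every sequence has a subsequence which converges, locally uniformly for $t>0$, to a weak solution of
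\[
\psi_t=\big(D(k_\ast(x/\sqrt t))\psi_x\big)_x .
\]
By the Gaussian bound, on each half-line the rescaled functions differ from their limit at infinity by at most $Ce^{-cx^2/t}+o(1)$, uniformly in $x$ for fixed $t$. The function $\phi_-+(\phi_d+2\pi n)e_\ast(x/\sqrt t)$ solves the same equation and obeys the same tail bounds. Its difference from $\psi$ therefore tends to $0$ in $L^2$ as $t\to0$, and vanishes by the energy inequality. Evaluating at $t=1$, and using the tail bounds once more, we find
\[
\sup_x\big|\phi(t,x)-\phi_--(\phi_d+2\pi n)e_\ast(x/\sqrt t)\big|\to0\qquad\text{as }t\to\infty.
\]
Together with (\ref{main.c}) this is (\ref{main.d}), and Theorem \ref{thm.2} is proved. \qed

\section{Discussion and Outlook}

For the systems (\ref{eqn}), and for end states in a fixed band of wavenumbers, we have described the large-time behavior of every solution with data in $\cX$. The only alternative to pure mixing is the survival of finitely many holes, which happens on a closed, nowhere dense set of data and does not alter the asymptotic current.

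The first remaining question is the width of the band. For the Ginzburg-Landau equation we do not know whether the theorems hold for all $|k_\pm|<1/\sqrt3$. The essential use of smallness is in (\ref{bQ}), where the energy released by phase slips is paid for by dissipation. At larger wavenumbers one would need another way to rule out a front of phase slips which invades a stable wave train.

The second question concerns systems without our structural assumptions. Proposition \ref{P.wind} relies on the two first integrals of the stationary equation, and the Swift-Hohenberg equation is only known to have one. For the genuinely nonlinear dispersion relations of \cite{IS} there is in general no energy, and a defect can act as a source that imposes its own wavenumber. A large data theory in that setting would have to include such defects among the asymptotic states.

\begin{thebibliography}{99}

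\bibitem{AdR} J. Alexopoulos and B. de Rijk, Nonlinear dynamics of reaction-diffusion wave trains under large and fully nonlocalized modulations, arXiv:2508.08637.

\bibitem{Ar} D. G. Aronson, Bounds for the fundamental solution of a parabolic equation, Bull. Amer. Math. Soc. 73 (1967).

\bibitem{BGSS} F. B\'ethuel, P. Gravejat, J.-C. Saut and D. Smets, Orbital stability of the black soliton for the Gross-Pitaevskii equation, Indiana Univ. Math. J. 57 (2008).

\bibitem{BK} J. Bricmont and A. Kupiainen, Renormalization group and the Ginzburg-Landau equation, Comm. Math. Phys. 150 (1992).

\bibitem{CE} P. Collet and J.-P. Eckmann, Solutions without phase-slip for the Ginsburg-Landau equation, Comm. Math. Phys. 145 (1992).

\bibitem{EGW} J.-P. Eckmann, Th. Gallay and C. E. Wayne, Phase slips and the Eckhaus instability, Nonlinearity 8 (1995).

\bibitem{GM} Th. Gallay and A. Mielke, Diffusive mixing of stable states in the Ginzburg-Landau equation, Comm. Math. Phys. 199 (1998).

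\bibitem{GS} Th. Gallay and S. Slijep\v{c}evi\'c, Energy flow in formally gradient partial differential equations on unbounded domains, J. Dynam. Differential Equations 13 (2001).

\bibitem{IS} S. Iyer and B. Sandstede, Mixing in reaction-diffusion systems: large phase offsets, Arch. Ration. Mech. Anal. 233 (2019); arXiv:1610.06527.

\bibitem{JNRZ} M. Johnson, P. Noble, L. M. Rodrigues and K. Zumbrun, Nonlocalized modulation of periodic reaction diffusion waves: the Whitham equation, Arch. Ration. Mech. Anal. 207 (2013).

\bibitem{LA} J. S. Langer and V. Ambegaokar, Intrinsic resistive transition in narrow superconducting channels, Phys. Rev. 164 (1967).

\bibitem{LM} J.-L. Lions and B. Malgrange, Sur l'unicit\'e r\'etrograde dans les probl\`emes mixtes paraboliques, Math. Scand. 8 (1960).

\bibitem{MS} A. Mielke and S. Schindler, Convergence to self-similar profiles in reaction-diffusion systems, arXiv:2303.01364.

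\bibitem{MS2} A. Mielke and S. Schindler, Existence of similarity profiles for diffusion equations and systems, arXiv:2301.10360.

\bibitem{Na} J. Nash, Continuity of solutions of parabolic and elliptic equations, Amer. J. Math. 80 (1958).

\bibitem{R} E. Risler, Global relaxation of bistable solutions for gradient systems in one unbounded spatial dimension, arXiv:1604.00804.

\bibitem{SSSU} B. Sandstede, A. Scheel, G. Schneider and H. Uecker, Diffusive mixing of periodic wave trains in reaction-diffusion systems, J. Differential Equations 252 (2012).

\bibitem{Ze} T. I. Zelenyak, Stabilization of solutions of boundary value problems for a second order parabolic equation with one space variable, Differential Equations 4 (1968).

\end{thebibliography}

\end{document}
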